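\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\AAA}{\mathcal A}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Cdim}{\operatorname{Confdim}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pf}{\medskip\noindent{\bf Proof:} }
\newcommand{\pfof}[1]{\medskip\noindent{\bf Proof of #1:} }
\newcommand{\done}{$\diamond$\medskip}

\title{Books, Carpets and Rigidity for Gromov--Thurston Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed Riemannian $4$-manifolds of negative sectional curvature whose fundamental groups have finite index in their quasi-isometry groups. They are Gromov--Thurston manifolds, that is, cyclic covers of a hyperbolic manifold branched along a totally geodesic surface. We show that every quasi-isometry of the universal cover is at bounded distance from an isometry of the singular hyperbolic metric. It follows that any finitely generated group quasi-isometric to one of these groups is commensurable with it, up to a finite kernel. It also follows that pattern rigidity, proved by Schwartz and Biswas in constant curvature, holds here for all patterns, including the empty one.
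\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine the full quasi-isometry group of some closed negatively curved manifolds which are not locally symmetric. Pattern rigidity theorems assume that a quasi-isometry preserves some extra structure. In our manifolds there is a pattern of hypersurfaces which can be read off from the coarse geometry, so that every quasi-isometry has to preserve it. This pattern turns out to be rigid.

\subsection{Statement of results}

Real hyperbolic space has an infinite dimensional group of quasi-isometries. In dimension at least three, those which preserve a pattern invariant under a cocompact lattice are close to isometries. This was proved by Schwartz \cite{Sch} for patterns of geodesics, by Biswas and Mj \cite{BM} for certain duality subgroups, and by Biswas \cite{Bi} in general. In the quaternionic and Cayley hyperbolic spaces no pattern is needed, by Pansu's theorem \cite{Pa1}. These results rest on differentiating the boundary map, and no such calculus is available in variable curvature. There, Mj \cite{Mj} proved rigidity for filling patterns of codimension one, under a bound on the conformal dimension.

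Margolis, Shepherd, Stark and Woodhouse \cite{MSSW} ask whether the quasi-isometries of a one-ended hyperbolic group can be taken with uniform constants, if the group is not a rank one lattice and does not split over a virtually cyclic subgroup. Closed negatively curved manifolds are the classical test case. As far as we know, the quasi-isometry group had not been determined for any such manifold that is not homotopy equivalent to a locally symmetric one.

We consider triples $(M,N,V)$ of the following kind. $M$ is a closed connected hyperbolic $4$-manifold. $N\subset M$ is a closed, connected, embedded, two-sided totally geodesic hypersurface. $V\subset N$ is a non-empty closed embedded totally geodesic surface which divides $N$ into two parts $N^+,N^-$, each with boundary $V$. We allow $V$ and $N^\pm$ to be disconnected. The triple has {\it width at least $w$} if the $w$-neighbourhood of $N$ is an embedded collar. Its {\it pages} are the universal covers of the components of $N^+$ and $N^-$. A page is a convex subset of $\HH^3$ bounded by disjoint planes, and its boundary at infinity is a round Sierpi\'nski carpet.

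Cut $M$ along $N^+$ and glue $k\geq 2$ copies of the result cyclically. This gives a closed manifold $M_k$, a cyclic cover of $M$ branched along $V$. Gromov and Thurston \cite{GT} showed that such covers carry Riemannian metrics of negative curvature. We work with the metric pulled back from $M$, which is hyperbolic except for a cone angle $2\pi k$ along the branch locus. Let $X_k$ be the universal cover of $M_k$ with this metric. The components of the preimage of $N$ in $X_k$ will be called {\it books}.

The invariant we use is the $\ell^p$-equivalence relation $\sim_p$ on the boundary of a hyperbolic space. Two points are equivalent if no continuous function of finite $p$-energy separates them (see Section 2.1). This relation is preserved by quasi-isometries. We write $\Cdim$ for the Ahlfors regular conformal dimension.

\begin{theorem}\label{classes}
For every $p>3$ there is $w=w(p)>0$ with the following property. Suppose $(M,N,V)$ has width at least $w$, and every page $F$ satisfies
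$$\Cdim(\partial F)<\frac{p}{p-1}.$$
Then there is $k_0$ such that, for $k\geq k_0$, the classes of $\sim_p$ in $\partial X_k$ with more than one point are exactly the boundaries of the books.
\end{theorem}

Since $p>3$ and the books are far apart, there are many functions of finite $p$-energy which are constant on each book. The main point is that all functions of finite $p$-energy are constant at infinity on each book. Stokes' theorem shows that the energy of a function on one boundary plane of a page is bounded by a constant times its energy on the others. A boundary plane lies in $2k$ pages, so for large $k$ any non-zero energy would multiply as one moves out through the book. Our main theorem is the following:

\begin{theorem}\label{main}
Let $X,X'$ be two spaces as in Theorem \ref{classes}, for the same $p$, with branching degrees at least the respective bounds $k_0$. Then every quasi-isometry $X\to X'$ is at bounded distance from a unique isometry. Moreover $\Isom(X)$ is discrete.
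\end{theorem}

Once the books are preserved, so are the regions between them. These have constant curvature and totally geodesic boundary, so a theorem of Bonk, Kleiner and Merenkov makes the boundary map M\"obius on each of them. The resulting isometries agree along the pages.

The hypothesis requires carpets of conformal dimension less than $3/2$. A reflection group defined over $\mathbb Q(\sqrt5)$ provides them:

\begin{theorem}\label{exist}
There are triples $(M,N,V)$ of arbitrarily large width satisfying the hypothesis on pages of Theorem \ref{classes} with $p=13/4$.
\end{theorem}

Fix such a triple of width at least $w(13/4)$, and put $G_k=\pi_1(M_k)$ for $k\geq k_0$.

\begin{cor}\label{qirig}
$G_k$ is the fundamental group of a closed Riemannian $4$-manifold of negative curvature, and has finite index in its quasi-isometry group. Any finitely generated group quasi-isometric to $G_k$ has a finite normal subgroup with quotient commensurable with $G_k$. The groups $G_k$ are pairwise not quasi-isometric.
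\end{cor}

So the question of \cite{MSSW} has a positive answer for these groups. Biswas \cite{Bi} showed that a cocompact Kleinian group and a non-conformal quasiconformal map generate a group whose closure contains a flow. For $G_k$ the picture is the opposite one, and the pattern rigidity question of Mosher, Sageev and Whyte \cite{MSW} is settled for all patterns at once:

\begin{cor}\label{pattern}
For any quasisymmetric homeomorphism $h$ of $\partial G_k$, the group $\langle G_k,h\rangle$ contains $G_k$ with finite index. In particular any quasi-isometry of $G_k$ pairing two symmetric patterns is induced by an abstract commensurator.
\end{cor}

\begin{cor}\label{clp}
$\partial G_k$ is homeomorphic to $S^3$, does not have the combinatorial Loewner property, and does not attain its conformal dimension.
\end{cor}

The general question remains open. Our argument is specific to dimension four, and it needs a branch locus which is crowded inside $N$. It says nothing about Gromov--Thurston manifolds whose branch locus has large normal injectivity radius.

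\subsection{Sources}
The idea of recognizing a vertex group of an amalgam as a class of $\sim_p$ is due to Bourdon \cite{Bo} and Bourdon--Kleiner \cite{BK}. The latter paper is the closest earlier work. It obtains in this way quasi-isometrically rigid groups with carpet boundary, and we use three of its theorems. Duality in $L^p$-cohomology is a standard tool, see \cite{Pa2}. Gluing M\"obius maps of Schottky sets is familiar from the rigidity of complexes made of hyperbolic manifolds with geodesic boundary, see \cite{La}; in such complexes the pieces are detected by the topology of the boundary, which here is just a sphere. Infinitely many quasi-isometry classes of topologically negatively curved $4$-manifolds are the subject of a recent preprint of Ma \cite{Ma}. What is new here is the estimate of Section 2 and its use to make hypersurfaces in a closed manifold coarsely visible.

\section{Functions on pages: Quantitative Estimates}

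Throughout, $p>1$ and $q=p/(p-1)$. For a hyperbolic space $Y$ we write $\partial Y$ for its boundary at infinity and $\overline Y=Y\cup\partial Y$.

\subsection{Functions of finite energy}

Let $Y$ be a proper geodesic hyperbolic space with a discrete cocompact group of isometries, and let $Y_0$ be a maximal $1$-separated subset. Let $A_p(\partial Y)$ be the space of restrictions to $\partial Y$ of continuous functions $u$ on $Y_0\cup\partial Y$ with
$$\sum_{x,y\in Y_0,\ d(x,y)\leq 3}|u(x)-u(y)|^p<\infty .$$
It is independent of $Y_0$, and is preserved by boundary maps of quasi-isometries. We write $z\sim_p z'$ if $u(z)=u(z')$ for all $u\in A_p(\partial Y)$. We need the following from \cite[Theorems 3.8, 1.2 and 1.6]{BK}, numbered as in the arXiv version.

\begin{theorem}[Bourdon--Kleiner]\label{BK}
\

\noindent (1) If $\partial Y$ is connected and $q>\Cdim(\partial Y)$, then $A_q(\partial Y)$ separates points.

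\smallskip\noindent (2) For each $\alpha\in(0,1)$ there is $D$ with the following property. Let $\mathcal C$ be a countable family of closed subsets of positive diameter in a bounded metric space, such that
$$d(C,C')\geq D\min(\diam C,\diam C')\quad\text{for distinct } C,C'\in\mathcal C.$$
Then any two distinct points not in a common member of $\mathcal C$ are separated by an $\alpha$-H\"older function which is constant on each member.

\smallskip\noindent (3) Let $Y$ as above be a simply connected $2$-complex with connected boundary, which is a union of $2$-cells meeting pairwise in at most a vertex or an edge. If each $2$-cell has at least $n\geq7$ sides and each edge lies in at most $m\geq 2$ cells, then
$$\Cdim(\partial Y)\leq 1+\frac{\log(m-1)}{\log(n-5)}.$$
\end{theorem}

For the rest of this section $F\subset\HH^3$ is a page, and we assume
$$q>\Cdim(\partial F).$$
The letter $\Pi$ denotes the planes bounding $F$. The fundamental group of the corresponding component of $N^\pm$ acts cocompactly on $F$, with finitely many orbits of such planes. Constants $C$ depend only on $F$ and $p$. For a smooth function $u$ on $F$ put
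$$[u]_p=\Big(\int_F\ \sup_{B(x,1)\cap F}|du|^p\ dx\Big)^{1/p}.$$
By bounded geometry,
\begin{equation}\label{trace}
\int_F|du|^p+\sum_\Pi\int_\Pi|du|^p\leq C\,[u]_p^p ,
\end{equation}
and likewise for $q$. Let $\AAA_p$ be the algebra of continuous functions on $\overline F$ which are smooth on $F$ and have $[u]_p<\infty$. Define $\AAA_q$ in the same way. Smoothing with an equivariant partition of unity shows that every element of $A_q(\partial F)$ extends to an element of $\AAA_q$.

\begin{lemma}\label{cutoff}
Given disjoint compact sets $K_0,K_1\subset\overline F$, there is $\chi\in\AAA_q$ with $0\leq\chi\leq1$, equal to $0$ near $K_0$ and to $1$ near $K_1$.
\end{lemma}

\pf The algebra $\AAA_q$ contains the constants and the compactly supported smooth functions. By Theorem \ref{BK}(1) it therefore separates the points of $\overline F$. By the Stone--Weierstrass theorem it has an element which is less than $1/4$ on $K_0$ and greater than $3/4$ on $K_1$. Compose this with a suitable smooth function $\R\to[0,1]$. \done

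\subsection{Extension from a boundary plane}

For a smooth function $u$ on a hyperbolic plane $\Pi$ with $du\in L^p$, put
$$\|u\|_\Pi=\inf\{\|du-df\|_{L^p(\Pi)}\ :\ f\in C_c^\infty(\Pi)\}.$$

\begin{lemma}\label{plane}
(1) $\|u\|_\Pi$ is the supremum of $\int_\Pi du\wedge dv$ over all $v\in W^{1,q}_{loc}(\Pi)$ with $\|dv\|_{L^q}\leq1$.

\smallskip\noindent (2) If $\|u\|_\Pi=0$, then $u-c\in L^p(\Pi)$ for some constant $c$.
\end{lemma}

\pf The wedge product identifies $1$-forms in $L^q$ isometrically with the dual of $1$-forms in $L^p$. The annihilator of $dC_c^\infty(\Pi)$ consists of the weakly closed forms, and these are exact. So (1) follows from the Hahn--Banach theorem.

A Busemann function on $\Pi$ has unit gradient and Laplacian $1$. Integrating by parts against it gives $\|f\|_{L^p}\leq p\|df\|_{L^p}$ for $f\in C_c^\infty(\Pi)$. Hence if $df_j\to du$ in $L^p$, then $f_j$ converges in $L^p$ to a function with differential $du$. This gives (2). \done

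\begin{prop}\label{extension}
Let $\Pi_0$ be a plane bounding $F$, and let $v\in W^{1,q}_{loc}(\Pi_0)$ have $dv\in L^q$. Then there is a smooth function $\tilde v$ on $F$ such that
$$[\tilde v]_q\leq C\|dv\|_{L^q(\Pi_0)}\qquad\text{and}\qquad \tilde v|_{\Pi_0}-v\in W^{1,q}(\Pi_0).$$
\end{prop}

\pf Let $H$ be the stabilizer of $\Pi_0$ in the group acting on $F$. It acts cocompactly on $\Pi_0$. Put $\Omega=\overline F\setminus\partial\Pi_0$. The nearest point projection $\Omega\to\Pi_0$ is continuous, proper and $H$-equivariant. So there is a compact set $K\subset\Omega$ with $HK=\Omega$.

By Lemma \ref{cutoff}, choose $\chi\in\AAA_q$ with $0\leq\chi\leq1$, equal to $1$ on $K$ and to $0$ near $\partial\Pi_0$. Its support projects into a disc $B\subset\Pi_0$. The functions
$$\chi_h=\frac{\chi\circ h^{-1}}{\sum_{h'\in H}\chi\circ h'^{-1}},\qquad h\in H,$$
form a partition of unity on $F$. On the support of $\chi$ the denominator is a finite sum and is at least $1$. Hence $[\chi_h]_q=[\chi_1]_q<\infty$. Let $v_h$ be the mean of $v$ over $hB$, and set
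$$\tilde v=\sum_{h\in H}v_h\chi_h .$$

The projection is $1$-Lipschitz on $F$. So there is a finite set $S\subset H$ such that, for $x\in hK\cap F$, only the functions $\chi_{hs}$ with $s\in S$ are non-zero on $B(x,1)$. On this ball
$$d\tilde v=\sum_{s\in S}(v_{hs}-v_h)\,d\chi_{hs}.$$
Integrating over $x$ gives
$$[\tilde v]_q^q\leq C\,[\chi_1]_q^q\sum_{h\in H}\sum_{s\in S}|v_{hs}-v_h|^q\leq C\|dv\|^q_{L^q(\Pi_0)} .$$
The last step is the Poincar\'e inequality on the translates of a disc containing $B$ and all $sB$, $s\in S$; these translates have bounded overlap.

On $\Pi_0$ we have $|\tilde v-v|\leq\sum_h\chi_h|v_h-v|$, which is in $L^q$ by the Poincar\'e inequality on the discs $hB$. Finally $d\tilde v\in L^q(\Pi_0)$ by (\ref{trace}). The constant can be chosen independently of $\Pi_0$, as there are finitely many orbits of planes. \done

\subsection{Two uses of Stokes' theorem}

Fix smooth compactly supported functions $\varphi_R:\HH^3\to[0,1]$ with $|d\varphi_R|\leq1$, equal to $1$ on the ball of radius $R$ about a base point.

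\begin{prop}\label{stokes}
There is a constant $C_0=C_0(F,p)$ such that, for every $u\in\AAA_p$ and every plane $\Pi_0$ bounding $F$,
$$\|u\|_{\Pi_0}^p\leq C_0\sum_{\Pi\neq\Pi_0}\|u\|_\Pi^p .$$
\end{prop}

\pf Let $v\in W^{1,q}_{loc}(\Pi_0)$ have $\|dv\|_{L^q}\leq1$, and let $\tilde v$ be given by Proposition \ref{extension}. By (\ref{trace}) and H\"older's inequality, the closed form $du\wedge d\tilde v$ is integrable on $F$ and on the union of the planes $\Pi$. With boundary orientations, Stokes' theorem gives
$$\sum_\Pi\int_\Pi\varphi_R\,du\wedge d\tilde v=\int_F d\varphi_R\wedge du\wedge d\tilde v .$$
The right side tends to $0$ as $R\to\infty$. Hence $\sum_\Pi\int_\Pi du\wedge d\tilde v=0$.

Since $C_c^\infty(\Pi_0)$ is dense in $W^{1,q}(\Pi_0)$, the integrals of $du\wedge dv$ and $du\wedge d\tilde v$ over $\Pi_0$ are equal. Using Lemma \ref{plane}(1) on each of the other planes,
$$\Big|\int_{\Pi_0}du\wedge dv\Big|\leq\sum_{\Pi\neq\Pi_0}\|u\|_\Pi\,\|d\tilde v\|_{L^q(\Pi)}\leq C\,[\tilde v]_q\Big(\sum_{\Pi\neq\Pi_0}\|u\|_\Pi^p\Big)^{1/p}.$$
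Now $[\tilde v]_q\leq C$. Take the supremum over $v$ and apply Lemma \ref{plane}(1) on $\Pi_0$. \done

\begin{prop}\label{constant}
If $u\in\AAA_p$ and $\|u\|_\Pi=0$ for every $\Pi$, then $u$ is constant on $\partial F$.
\end{prop}

\pf By Lemma \ref{plane}(2) there are constants $c_\Pi$ with $u-c_\Pi\in L^p(\Pi)$. As $u$ is continuous on $\overline\Pi$, it equals $c_\Pi$ on the circle $\partial\Pi$. These circles are dense in $\partial F$. So it suffices to show that $c_{\Pi_1}=c_{\Pi_2}$ for any two planes $\Pi_1,\Pi_2$.

Let $\gamma$ be the complete geodesic perpendicular to $\Pi_1$ and $\Pi_2$. It meets no other $\Pi$, and its endpoints are not in $\partial F$. Let $E$ be a plane containing $\gamma$, and $E^+$ a half-space bounded by $E$. The endpoints of $\gamma$ cut the circle $\partial E$ into two arcs, which meet $\partial F$ in disjoint compact sets $K_0,K_1$. Choose $v\in\AAA_q$ equal to $0$ near $K_0$ and to $1$ near $K_1$. Then $dv$ has compact support on $F\cap E$.

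The argument with $\varphi_R$ in the previous proof, applied to $F\cap E^+$, gives
\begin{equation}\label{half}
\int_{F\cap E}du\wedge dv+\sum_\Pi\int_{\Pi\cap E^+}du\wedge dv=0 .
\end{equation}
Let $\ell_\Pi=\Pi\cap E$, which is a line or is empty, oriented as part of the boundary of $F\cap E$. Writing $du\wedge dv=d(u\,dv)$, the first term of (\ref{half}) is $\sum_\Pi\int_{\ell_\Pi}u\,dv$.

On $\Pi$ we write instead $du\wedge dv=d((u-c_\Pi)\,dv)$. The form $(u-c_\Pi)\,dv$ is integrable on $\Pi$, so Stokes' theorem applies again after cutting off by $\varphi_R$. The line $\ell_\Pi$ inherits the opposite orientation from $\Pi\cap E^+$. Hence
$$\int_{\Pi\cap E^+}du\wedge dv=-\int_{\ell_\Pi}(u-c_\Pi)\,dv .$$
Thus (\ref{half}) reads $\sum_\Pi c_\Pi\int_{\ell_\Pi}dv=0$.

For $\Pi\neq\Pi_1,\Pi_2$ the line $\ell_\Pi$ does not cross $\gamma$. Its ends lie in the same $K_i$, so $\int_{\ell_\Pi}dv=0$. The lines $\ell_{\Pi_1},\ell_{\Pi_2}$ join $K_0$ to $K_1$ in opposite directions, so they contribute $\pm(c_{\Pi_1}-c_{\Pi_2})$. Therefore $c_{\Pi_1}=c_{\Pi_2}$. \done

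\section{Recognizing books}

\subsection{Books, chambers and walls}

Let $(M,N,V)$ have width at least $w$, and let $X=X_k$. The preimage of $N$ in $M_k$ consists of $k$ copies each of $N^+$ and $N^-$, glued along $V$. The manifold $M_k$ is obtained by attaching to it $k$ copies of $M$ cut along $N$. The attaching maps are locally isometric embeddings of totally geodesic boundary components. By the gluing theorems of \cite[II.11]{BH}, $X$ is a CAT$(-1)$ space with the following structure.

\smallskip
(a) Each book is convex. It is a union of copies of the pages, glued along hyperbolic planes which we call {\it bindings}. Each binding lies in $2k$ pages, and the incidence graph of pages and bindings in a book is a tree.

\smallskip
(b) The closures of the components of the complement of the books will be called {\it chambers}. A chamber $P$ is convex, and is isometric to the universal cover of a component of $M$ cut along $N$. So it is a convex subset of $\HH^4$, bounded by hyperplanes at mutual distance at least $2w$. We call these hyperplanes {\it walls}.

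\smallskip
(c) The chambers and books are the vertices of a tree whose edges are the walls. A wall $W$, lying in a chamber $P$ and a book $B$, divides $X$ into two closed convex sets $X^W\supset P$ and $X_W\supset B$ with intersection $W$. The complement of the interior of $P$ is the disjoint union of the sets $X_W$, for $W$ a wall of $P$.

\smallskip
(d) Each page lies in exactly two chambers. The $2k$ chambers containing a binding are arranged cyclically, consecutive ones sharing a page which contains the binding.

\smallskip
Closed convex subsets of $X$ at positive distance have disjoint boundaries at infinity. In particular this holds for distinct books.

We also recall the Riemannian metric of \cite{GT}. In a tube around the branch locus the singular metric is
$$dr^2+k^2\sinh^2r\,d\theta^2+\cosh^2r\,g_V .$$
Replace $k\sinh r$ by a smooth function $\sigma$ with $\sigma''>0$ for $r>0$, equal to $\sinh r$ near $0$ and to $k\sinh r$ near the edge of the tube. The new metric is smooth and has negative curvature. Consequently $\partial X$ is homeomorphic to $S^3$.

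\subsection{Functions coming from chambers}

\begin{prop}\label{separate}
For $p>3$ there is $w(p)$ with the following property. If the width is at least $w(p)$, then for any $k$, two distinct points $z,z'\in\partial X$ with $z\sim_p z'$ lie in the boundary of a common book.
\end{prop}

\pf Fix $\alpha$ with $3/p<\alpha<1$, and let $D$ be given by Theorem \ref{BK}(2). Suppose $z\neq z'$ do not lie in the boundary of a common book. Then the geodesic joining them contains an interior point $o$ of some chamber $P$. Let $\theta:\overline X\setminus\{o\}\to S^3$ send a point to the direction in which it is seen from $o$. This map is continuous.

For a wall $W$ of $P$, let $D_W\subset S^3$ be the closed spherical cap of directions from $o$ to $\overline W$. It is smaller than a hemisphere, and it contains $\theta(X_W)$ by (c). Suppose two such caps have angular radii $r_1\leq r_2$ and are at angular distance $2r_1\Delta$. The distance $d$ between the corresponding walls satisfies
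$$\cosh d=1+\frac{2\sin(r_1\Delta)\sin(r_1+r_2+r_1\Delta)}{\sin r_1\sin r_2}\leq1+\frac{\pi^2}{2}\Delta(2+\Delta).$$
Since $d\geq2w$, we have $\Delta\geq D$ once $w$ is large in terms of $D$. This defines $w(p)$.

The points $\theta(z),\theta(z')$ are antipodal, so they do not lie in a common cap. By Theorem \ref{BK}(2) there is an $\alpha$-H\"older function $h$ on $S^3$ which separates them and is constant on each $D_W$. Put $u=h\circ\theta$. It is constant on each $X_W$.

Let $X_0$ be a maximal $1$-separated subset of $X$, and give $u$ any value at $o$. If $x,y\in X_0$ satisfy $d(x,y)\leq3$ and $u(x)\neq u(y)$, then $x$ is within distance $3$ of $P$. By the CAT$(-1)$ inequality, $|u(x)-u(y)|=O(e^{-\alpha d(o,x)})$. Since $P\subset\HH^4$ and $X$ has bounded geometry, there are $O(e^{3n})$ such pairs with $d(o,x)\leq n$. As $\alpha p>3$, the sum of $|u(x)-u(y)|^p$ converges. So $u|_{\partial X}\in A_p(\partial X)$, and $z\not\sim_p z'$. \done

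\subsection{Functions on books}

\begin{prop}\label{rigid}
Suppose that every page $F$ has $\Cdim(\partial F)<q$. Let $C_0$ be the largest of the constants of Proposition \ref{stokes} for the finitely many isometry types of pages. If $2k-1\geq C_0$, then every function in $A_p(\partial X)$ is constant on the boundary of each book.
\end{prop}

\pf We first smooth the function. Take a finite smooth partition of unity on $M$ subordinate to small balls, each centred on $V$ or disjoint from $V$. Pull it back to $X$, and split each function according to the components of the preimage of its ball. This gives a locally finite partition of unity $\{\psi_i\}$ on $X$. The $\psi_i$ have uniformly bounded supports, and are smooth on each page with uniformly bounded gradients.

Given a function $u_0$ on $X_0\cup\partial X$ as in the definition of $A_p$, put $u=\sum u_0(x_i)\psi_i$, where $x_i\in X_0$ is within distance $1$ of the support of $\psi_i$. Then $u$ extends continuously to $\overline X$ with the same boundary values. On each page it belongs to $\AAA_p$. By bounded geometry,
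\begin{equation}\label{finite}
\sum_\Pi\|u\|_\Pi^p\leq\sum_\Pi\int_\Pi|du|^p<\infty,
\end{equation}
where the sums run over all bindings in $X$.

Fix a binding $\Pi_0$ in a book $B$. Say that a binding of $B$ has generation $n$ if it is at distance $2n$ from $\Pi_0$ in the incidence tree of (a). Let $S_n$ be the sum of $\|u\|_\Pi^p$ over the bindings of generation $n$.

A binding of generation $n$ lies in at least $2k-1$ pages leading away from $\Pi_0$. The other bindings of these pages have generation $n+1$, and each binding of generation $n+1$ arises exactly once in this way. Summing Proposition \ref{stokes} over these pages gives
$$(2k-1)\,S_n\leq C_0\,S_{n+1}.$$
So $S_n$ is non-decreasing. It is summable by (\ref{finite}), hence zero. Thus $\|u\|_\Pi=0$ for every binding of $B$.

By Proposition \ref{constant}, $u$ is constant on the boundary at infinity of each page of $B$. Adjacent pages share a circle at infinity, so the constant is the same for all pages of $B$. The stabilizer of $B$ acts cocompactly on $B$, hence minimally on $\partial B$. So the boundaries of the pages are dense in $\partial B$, and $u$ is constant on $\partial B$. \done

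\pfof{Theorem \ref{classes}} By Proposition \ref{rigid}, the boundary of each book lies in a single class. By Proposition \ref{separate}, any two distinct equivalent points lie in the boundary of a common book. Since these boundaries are pairwise disjoint, the theorem follows. \done

\section{Applications}

\subsection{Quasi-isometries}

Let $X,X'$ be as in Theorem \ref{main}, and let $f:\partial X\to\partial X'$ be the boundary map of a quasi-isometry. It is quasisymmetric for visual metrics, and it preserves $\sim_p$. By Theorem \ref{classes} it induces a bijection between the boundaries of books.

\begin{lemma}\label{chambers}
The map $f$ induces a bijection between the boundaries at infinity of the chambers of $X$ and those of $X'$.
\end{lemma}

\pf For a wall $W$ put $U_W=\partial X\setminus\partial X_W$. The complement of the $2$-sphere $\partial W$ in $\partial X\cong S^3$ is the disjoint union of the non-empty open sets $U_W$ and $\partial X\setminus\partial X^W$. By the Jordan--Brouwer theorem, $U_W$ is connected and has frontier $\partial W$.

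For a book $B$, the set $\partial X\setminus\partial B$ is the disjoint union of the sets $U_W$ with $W\subset B$. These are therefore its components. It follows that $f$ induces a bijection of walls, respecting the sets $U_W$, $\partial X_W$ and $\partial W$.

Let $W_0$ be a wall of a chamber $P$. We claim that the other walls of $P$ correspond to the maximal sets of the form $\partial X_W$ contained in $U_{W_0}$. Indeed, for the walls $W\neq W_0$ of $P$, the sets $\partial X_W$ are pairwise disjoint and lie in $U_{W_0}$. Conversely suppose $\partial X_{W'}\subset U_{W_0}$. Then $X_{W'}$ does not contain $P$, because $\partial W_0\not\subset U_{W_0}$. By the tree structure in (c), $X_{W'}\subset X_W$ for some wall $W$ of $P$, and $W\neq W_0$. This proves the claim.

So the walls of $P$ correspond to the walls of a single chamber $P'$ of $X'$. Since $\partial P$ is the closure of the union of the boundaries of its walls, $f(\partial P)=\partial P'$. The same applies to $f^{-1}$. \done

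A {\it Schottky set} in $S^n$ is the complement of a union of at least three disjoint open round balls. We use the following result \cite[Theorem 1.1]{BKM}.

\begin{theorem}[Bonk--Kleiner--Merenkov]\label{BKM}
For $n\geq2$, a quasisymmetric map from a Schottky set of measure zero in $S^n$ onto another Schottky set in $S^n$ is the restriction of a M\"obius transformation.
\end{theorem}

\pfof{Theorem \ref{main}} Regard a chamber $P$ as a subset of $\HH^4$. Then $\partial P$ is a Schottky set with convex hull $P$. It has measure zero, being the limit set of a convex cocompact group with non-empty domain of discontinuity. Since $P$ is convex in $X$, the visual metric of $\partial X$ restricts on $\partial P$ to a metric quasisymmetric to the spherical one. By Lemma \ref{chambers} and Theorem \ref{BKM}, $f|_{\partial P}$ is the boundary map of an isometry $\phi_P$ from $P$ onto a chamber of $X'$.

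Suppose that chambers $P_1,P_2$ share a page $F$. Then $\phi_{P_1}$ and $\phi_{P_2}$ restrict to isometric embeddings $F\to X'$ with the same boundary map. For distinct $z_1,z_2,z_3\in\partial F$, both send the projection of $z_3$ on the line $z_1z_2$ to the projection of $f(z_3)$ on the line $f(z_1)f(z_2)$. So they agree on every line with endpoints in $\partial F$. The set where they agree is closed and convex, hence is all of $F$.

By (d), the maps $\phi_P$ therefore fit together into a map $\phi:X\to X'$. It is $1$-Lipschitz, because $X$ is a length space and the chambers are locally finite. The same construction for $f^{-1}$ gives its inverse, so $\phi$ is an isometry. Its boundary map agrees with $f$ on the dense union of the sets $\partial P$, hence everywhere. Thus the quasi-isometry is at bounded distance from $\phi$. An isometry of $X$ acting trivially on $\partial X$ is the identity on every chamber, which gives uniqueness.

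It remains to prove discreteness. For a chamber $P$, the group $\Isom(P)$ is a closed subgroup of $\Isom(\HH^4)$ permuting the locally finite family of walls. Its identity component preserves each wall. Every point of $\partial P$ is a limit of spheres $\partial W$ with diameters tending to $0$. So the identity component fixes $\partial P$ pointwise and is trivial, and $\Isom(P)$ is discrete.

Isometries of $X$ permute the chambers, by Lemma \ref{chambers}. So an isometry close enough to the identity preserves $P$ and is the identity on it. If an isometry is the identity on one chamber, it preserves each chamber sharing a page with it and fixes that page pointwise. It is then the identity on that chamber too. Any two chambers are joined by a chain of such adjacencies. Hence the isometry is trivial. \done

\subsection{An arithmetic example}

\pfof{Theorem \ref{exist}} Let $\tau=2\cos(\pi/5)=(1+\sqrt5)/2$ and $\mathcal O=\Z[\tau]$. On $L=\mathcal Oe_1\oplus\dots\oplus\mathcal Oe_4$ consider the form
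$$\langle e_i,e_i\rangle=2,\qquad\langle e_i,e_j\rangle=-\tau\quad(i\neq j).$$
Its matrix has eigenvalues $2+\tau$, three times, and $2-3\tau$. So it has signature $(3,1)$, and its Galois conjugate is positive definite. Put
$$t_i=\tau^2\sum_{j\neq i}e_j-2e_i .$$
Using $\tau^2=\tau+1$ one finds, for $j\neq i$ and with $\kappa=6\tau+7$,
$$\langle t_i,e_j\rangle=0,\qquad\langle t_i,e_i\rangle=-\kappa,\qquad\langle t_i,t_i\rangle=2\kappa,\qquad\langle t_i,t_j\rangle=-\tau^2\kappa .$$
The reflections in $e_i$ and $t_i$ are $x\mapsto x-\langle x,e_i\rangle e_i$ and $x\mapsto x+x_it_i$, where $x_i$ is the $i$-th coordinate. So they preserve $L$.

The four planes $e_i^\perp\subset\HH^3$ bound a regular tetrahedron with dihedral angles $\pi/5$, whose vertices lie beyond infinity. The plane $t_i^\perp$ is orthogonal to the three faces at one vertex and truncates that vertex. It is disjoint from the fourth face and from the other truncating planes, since $\sqrt\kappa/2>1$ and $\tau^2/2>1$. The truncated tetrahedron $T$ is thus a compact Coxeter polyhedron. Let $\Lambda$ be its reflection group, and let $A<\Lambda$ be generated by the reflections in $e_1,\dots,e_4$.

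The truncating faces are pairwise disjoint and meet the other faces at right angles. Hence $F=A\cdot T$ is a convex set bounded by disjoint planes, and the $\Lambda$-translates of $F$ tile $\HH^3$. The tiling is two-coloured by the character $\Lambda\to\Z/2$ which is trivial on $A$ and non-trivial on the reflections in the $t_i$. Let $\Lambda_0$ be the kernel of this character.

The group $A$ acts geometrically on $F$, and also on its Davis complex. The latter is a simply connected $2$-complex made of decagons. Each edge lies in three decagons, and two decagons meet in at most an edge. By Theorem \ref{BK}(3),
$$\Cdim(\partial F)\leq1+\frac{\log2}{\log5}<\frac{13}{9},$$
where the last inequality is $2^9<5^4$. For $p=13/4$ we have $p/(p-1)=13/9$.

Now add to $L$ an orthogonal basis vector $e_5$ with $\langle e_5,e_5\rangle=2$. The integral isometries of the resulting form give a cocompact arithmetic lattice of standard type in $\Isom(\HH^4)$. It contains $\Lambda_0$, acting on $\HH^3=e_5^\perp$ and preserving its sides. Let $\Gamma$ be a torsion-free subgroup of finite index in this lattice, and put $H=\Gamma\cap\Lambda_0$ and $N=\HH^3/H$. The planes of the tiling project to an embedded surface $V$, which divides $N$ into the two colours $N^\pm$. All pages are isometric to $F$.

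Geometrically finite subgroups of cocompact standard arithmetic lattices are separable \cite{BHW}. So $H$ is separable in $\Gamma$. The closed $w$-neighbourhood of $N$ in $\HH^4/H$ is compact. By Scott's criterion \cite{Sc}, it embeds in $M=\HH^4/\Gamma'$ for some subgroup $\Gamma'$ of finite index in $\Gamma$ containing $H$. The triple $(M,N,V)$ has width at least $w$. \done

\subsection{Quasi-isometric rigidity and pattern rigidity}

\pfof{Corollary \ref{qirig}} The Riemannian metric was described in Section 3.1. By Theorem \ref{main}, the quasi-isometry group of $G_k$ is the discrete group $\Isom(X_k)$. It acts properly on $X_k$ and contains the cocompact group $G_k$, which therefore has finite index.

A finitely generated group $\Gamma$ quasi-isometric to $G_k$ quasi-acts on $X_k$, properly and coboundedly, with uniform constants. By stability of quasigeodesics, the distance from a quasi-isometry to the isometry with the same boundary map is bounded in terms of its constants. So we get a homomorphism $\Gamma\to\Isom(X_k)$ defining a proper cocompact action. Its kernel is finite and its image has finite index.

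Finally, if $G_k$ and $G_l$ are quasi-isometric, then $X_k$ and $X_l$ are isometric by Theorem \ref{main}. Comparing cone angles gives $k=l$. \done

\pfof{Corollary \ref{pattern}} A quasisymmetric homeomorphism of $\partial G_k$ is the boundary map of a quasi-isometry, hence of an element of $\Isom(X_k)$. This group contains $G_k$ with finite index, so each of its elements commensurates $G_k$. \done

\pfof{Corollary \ref{clp}} The boundary is a $3$-sphere by Section 3.1. If it had the combinatorial Loewner property, then each $A_p(\partial G_k)$ would either separate points or consist of constants \cite{BK}. Theorem \ref{classes} shows that neither holds for $p=13/4$. A hyperbolic group boundary which attains a conformal dimension greater than one is quasisymmetric to a Loewner space \cite{BoK}, and so has the combinatorial Loewner property \cite{BK}. Hence the conformal dimension of $\partial G_k$ is not attained. \done

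\end{document}
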